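\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sP}{\mathsf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Sharp estimates of Dirichlet heat kernels\\ in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove sharp two-sided short-time estimates of the Dirichlet heat kernel
$p_D(t,x,y)$ for every convex, uniformly $\mathcal C^{1,1}$ or
$\mathcal C^{1,\alpha}$ domain. They depend only on the distance to the
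boundary along the segment $[x,y]$. For convex domains without smoothness we
obtain a sharp factorization, and bounds by an integral of
Ornstein--Uhlenbeck eigenvalues. The integral gives the exact order of $p_D$
for all bounded semialgebraic or subanalytic convex domains, and it leads to
product formulas for polyhedra, wedges and Weyl chambers. Finally, we
construct a smooth strictly convex planar domain whose heat kernel has no
elementary sharp estimate.
\end{abstract}

\section{Introduction}

Let $p(t,x,y)=(4\pi t)^{-n/2}e^{-|x-y|^2/4t}$, let $p_D$ be the Dirichlet heat
kernel of a domain $D\subset\R^n$, and let $\delta_D$ be the distance to $D^c$.
The classical estimates of Zhang \cite{Z} and Varopoulos \cite{V} capture the
decay of $p_D$ at the boundary, but determine it only up to a factor
$e^{c|x-y|^2/t}$. For convex $D$ the correct exponent is that of $p$, and the
problem is to find, up to multiplicative constants, the ratio
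\[
 h_D(t,x,y)=\frac{p_D(t,x,y)}{p(t,x,y)} .
\]
For bounded $D$ only small times are in question, since large times are
governed by the ground state \cite{DS}.

Ma{\l}ecki and Serafin \cite{MS} solved the problem for the ball. The closest
general result is due to Serafin \cite[Theorems 3.4 and 4.3]{S}. For convex,
uniformly $\mathcal C^{1,1}$ domains and $t<T$ he proved
\begin{equation}\label{eq:S}
\begin{aligned}
 h_D&\gtrsim \Big(1\wedge\frac{\delta_D(x)\delta_D(y)}t\Big)
 +\Big(1\wedge\frac{\delta_D(x)\delta_D(\frac{x+y}2)}t\Big)
  \Big(1\wedge\frac{\delta_D(y)\delta_D(\frac{x+y}2)}t\Big),\\
 h_D&\lesssim \Big(1\wedge\frac{\delta_D(x)\delta_D(y)}t\Big)
 +\Big(1\wedge\frac{\delta_D(x)\delta_{H_x}(y)}t\Big)
  \Big(1\wedge\frac{\delta_D(y)\delta_{H_y}(x)}t\Big),
\end{aligned}
\end{equation}
where $H_x\supset D$ is a supporting half-space nearest to $x$. He showed that
these bounds are sharp for certain classes of strictly convex domains, and that
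neither is sharp for the stadium. The true order of $h_D$, and whether it has an
elementary form, were left open. For domains with corners, sharp estimates are
known in some Weyl chambers: see \cite{GS} for type $A_n$, \cite{St} for wedges
of angle $\pi/3$ and $\pi/4$, and \cite{AT,L} for related bounds on Dunkl
kernels.

Our first result closes the gap in \eqref{eq:S} for all the domains considered
there. Put $\ell_s=(1-s)x+sy$, and let $b$ be the standard one-dimensional
Brownian bridge on $[0,1]$. For every convex, uniformly $\mathcal C^{1,\alpha}$
domain, $0<\alpha\le1$, and $t<T$ (Theorem \ref{thm:smooth}),
\begin{equation}\label{eq:main}
 p_D(t,x,y)\approx p(t,x,y)\,
 \PP\big(\sqrt{2t}\,b_s<\delta_D(\ell_s)\text{ for all }s\in[0,1]\big).
\end{equation}
Smoothness can be dropped altogether at the price of a less explicit factor. For
every bounded convex domain and $t<T$, and for every convex cone and all $t$
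(Theorem \ref{thm:fact}),
\begin{equation}\label{eq:fact}
 p_D(t,x,y)\approx S_D(t,x,y)\,p(t,x,y)\,S_D(t,y,x).
\end{equation}
Here $S_D(t,x,y)$ is the probability that Brownian motion started at $x$, with
drift $(y-x)/t$, stays in $D$ up to time $t/2$. This is a factorization of the
kind found in \cite{V,BGR}, but with the exact Gaussian exponent.

We next evaluate these probabilities. Let $\lambda(A)$ be the first Dirichlet
eigenvalue of $-\Delta+z\cdot\nabla$ in $A$, and let
$\nu(c)=\lambda((-\infty,c))$. Thus $\nu(c)$ is the least positive zero of the
parabolic cylinder function $\nu\mapsto \mathrm D_\nu(-c)$. Put
\begin{equation}\label{eq:I}
 I=\int_0^1\lambda\bigg(\frac{D-\ell_s}{\sqrt{2ts(1-s)}}\bigg)\frac{ds}{2s(1-s)},
 \qquad
 I_0=\int_0^1\nu\bigg(\frac{\delta_D(\ell_s)}{\sqrt{2ts(1-s)}}\bigg)\frac{ds}{2s(1-s)} .
\end{equation}
For all convex domains, all dimensions and all times we prove
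\begin{equation}\label{eq:spectral}
 e^{-I-6(J-I)}\le h_D\le e^{-I}\le e^{-I_0},
\end{equation}
where $J$ is the variant of $I$ defined in \eqref{eq:IJ}. The defect $J-I$ is
bounded for $t<T$ if, for example, $D$ is bounded and semialgebraic or
subanalytic. Then (Theorem \ref{thm:tame})
\begin{equation}\label{eq:tame}
 p_D\approx p\,e^{-I},\qquad\text{and}\qquad
 p_D\approx p\,e^{-I_0}\quad\text{if }D\text{ is also }\mathcal C^{1,\alpha}.
\end{equation}
This covers the stadium and all bounded convex domains with analytic boundary,
in any dimension. For polyhedra the integral becomes a finite product (Theorem
\ref{thm:poly}). In particular we obtain sharp estimates in all convex wedges,
and the estimate conjectured for Weyl chambers in \cite[Conjecture 2.1]{GS}, for
every root system.

One would like an elementary formula, in the style of \eqref{eq:S}, for every
smooth convex domain. We show that there is none (Theorem \ref{thm:no}). For a
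certain strictly convex $\mathcal C^\infty$ planar domain, $h_D$ is not
comparable to any elementary function of $t$ and finitely many functions of
$(x,y)$. Estimate \eqref{eq:tame} also fails for this domain, while
\eqref{eq:main} holds. We do not obtain sharp large-time estimates for domains
that are thin at large scales, such as paraboloids. In that range we prove only
\eqref{eq:spectral}.

The proofs turn the Brownian bridge into an Ornstein--Uhlenbeck process in a
moving convex set. This time change and the exponent $\nu$ are classical in
one-dimensional boundary crossing problems \cite{Br,U}. Log-concavity with
respect to the barrier is used in a similar setting in \cite{MM}. Our lower bound
follows a logarithmic functional, as in Nash's argument \cite{N}, and controls it
by reverse hypercontractivity, in the spirit of \cite{CR}.

Section 2 fixes the notation and proves two inequalities for Gaussian
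eigenvalues. Upper bounds are in Section 3 and lower bounds in Section 4.
Section 5 contains the two-sided estimates and the examples.

\section{Preliminaries}

\subsection{Notation}

Throughout, $D\subsetneq\R^n$ is a convex domain, $x,y\in D$ and $t>0$. The
constants $c,C$, and those implicit in $\lesssim$ and $\approx$, depend only on
$n$ and on the parameters named in the statement at hand. The standard Gaussian
measure is $\gamma$, and $\|\cdot\|_q$ is the norm of $L^q(\gamma)$. We also use
the finite measure $\mu(dz)=e^{-|z|^2/8}dz$.

A triple $(t,x,y)$ is \emph{$\kappa$-fat} if each of the sets
$D\cap B(x,\sqrt t)$ and $D\cap B(y,\sqrt t)$ contains a ball of radius
$\kappa\sqrt t$. If $D$ is bounded, one $\kappa=\kappa(D,T)>0$ serves for all
$x,y$ and $t<T$, as one sees by shrinking an inscribed ball towards $x$ or $y$.
If $D$ is a cone or a Lipschitz epigraph, one $\kappa$ serves for all triples.

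Let $0<\alpha\le1$. We write $D\in\mathcal C^{1,\alpha}_M$ if for each
$a\in\partial D$ there is a unit vector $e_a$ such that
\[
 \{a+w:\ w\cdot e_a+M|w|^{1+\alpha}<0\}\subset D .
\]
Every bounded convex $\mathcal C^{1,\alpha}$ domain has this property for some
$M$. For $\alpha=1$ it is the inner ball condition with radius $1/(2M)$, so it
holds for all the domains in \eqref{eq:S}. The vector $e_a$ is the unique outer
normal at $a$. For $a\in D$ we choose a nearest boundary point $a'$ and put
$e_a=e_{a'}$, so that $a'=a+\delta_D(a)e_a$. Then
\begin{equation}\label{eq:sandwich}
 \{w: w\cdot e_a+4M|w|^{1+\alpha}<\delta_D(a)\}\subset D-a
 \subset\{w:w\cdot e_a<\delta_D(a)\}.
\end{equation}
The first inclusion is trivial for $|w|<\delta_D(a)$, and otherwise follows from
$|w-\delta_D(a)e_a|\le2|w|$. It shows that all triples with $t<T$ are
$\kappa$-fat, with $\kappa=\kappa(\alpha,M,T)$.

Let $N(D)$ be the supremum, over $x,y\in D$ and $w\in\R^n$, of the number of
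connected components of
\[
 \{s\in(0,1):\ \ell_s+\sqrt{s(1-s)}\,w\notin D\}.
\]
We call $D$ \emph{tame} if $N(D)<\infty$. By uniform finiteness
\cite[Chapter 3]{vdD}, every convex domain definable in an o-minimal expansion of
the real field is tame. This includes semialgebraic domains, bounded subanalytic
domains, and the sets $\{x_n>a|(x_1,\dots,x_{n-1})|^q\}$ with $a>0$, $q\ge1$;
see \cite{DM}.

\subsection{Brownian motion}

Let $W$ be Brownian motion with generator $\Delta$. The ratio $h_D(t,x,y)$ is the
probability that its bridge from $x$ to $y$ of duration $t$ stays in $D$. We
always relate $s\in(0,1)$ to $\tau\in\R$ by
\[
 \tau=\frac12\log\frac s{1-s},\qquad d\tau=\frac{ds}{2s(1-s)},\qquad
 \sigma_\tau=\sqrt{2ts(1-s)}=\frac{\sqrt{t/2}}{\cosh\tau}.
\]
Comparing covariances, the bridge at time $ts$ equals $\ell_s+\sigma_\tau U_\tau$,
where $(U_\tau)_{\tau\in\R}$ is the stationary Ornstein--Uhlenbeck process with
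generator $L=\Delta-z\cdot\nabla$. This process is reversible, with invariant law
$\gamma$. We denote its semigroup by $\sP_r$, and the semigroup killed outside $A$
by $\sP^A_r$. We use two standard facts. The first is Nelson's inequality
$\|\sP_1f\|_4\le\|f\|_2$ \cite[Chapter 5]{BGL}. The second is the log-concavity of
Gaussian measures on path space \cite{Bo}.

A \emph{tube} is a family $K=(K_\tau)_{\tau\in\R}$ of open convex sets such that,
for some $\varepsilon>0$ and all $\tau,\tau'$,
\begin{equation}\label{eq:tube}
 B(0,\varepsilon e^{|\tau|})\subset K_\tau,\qquad
 e^{-|\tau-\tau'|}K_\tau\subset K_{\tau'} .
\end{equation}
It is \emph{$\kappa$-fat} if each $K_\tau\cap B(0,1)$ contains a ball of radius
$\kappa$. The gauge function of $K_\tau$ is jointly continuous in $(\tau,z)$.
Hence intersections of the sets $K_\tau$ over compact intervals are open, and
\[
 K^-_\tau=\bigcap_{|\tau'-\tau|\le1}K_{\tau'}\supset e^{-1}K_\tau
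\]
is again a tube. For $-\infty\le i\le j\le\infty$ we put
\[
 \Pi_K[i,j]=\PP\big(U_\tau\in K_\tau\text{ for all real }\tau\in[i,j]\big),
 \qquad \Pi_K=\Pi_K[-\infty,\infty].
\]

By convexity, $D-\ell_s=(1-s)(D-x)+s(D-y)$. Therefore
\begin{equation}\label{eq:KD}
 K_\tau=\frac{D-\ell_s}{\sigma_\tau}
 =\frac{e^{-\tau}(D-x)+e^{\tau}(D-y)}{\sqrt{2t}}
\end{equation}
is a tube, which we call \emph{the tube of $D$}, and $h_D(t,x,y)=\Pi_K$. If
$(t,x,y)$ is $\kappa$-fat, then so is this tube. Indeed, a convex combination of
the two given balls lies in $D\cap B(\ell_s,\sqrt t)$, and we may shrink it
towards $\ell_s$ by the factor $\sigma_\tau/\sqrt t<1$.

Let $f:[0,1]\to(0,\infty)$ be continuous and concave, and put
\[
 g(\tau)=\frac{f(s)}{\sqrt{s(1-s)}},\qquad
 \Psi[f]=\PP\big(b_s<f(s)\text{ for all }s\big),\qquad
 I_0[f]=\int_\R\nu(g(\tau))\,d\tau .
\]
Since $f$ is an infimum of positive affine functions, $g$ is an infimum of
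functions $a_1e^{-\tau}+a_2e^{\tau}$ with $a_1,a_2>0$. So the half-lines
$(-\infty,g(\tau))$ form a $\frac12$-fat tube, whose probability is $\Psi[f]$.
The \emph{profile} of $(t,x,y)$ is the concave function
$f(s)=\delta_D(\ell_s)/\sqrt{2t}$. For the profile we have
$g(\tau)=\delta_{K_\tau}(0)$ and $I_0[f]=I_0$.

\subsection{Inequalities for Gaussian eigenvalues}

For a nonempty open convex set $A$ we have
$\lambda(A)=\inf\int|\nabla F|^2d\gamma$, the infimum being over
$F\in C_c^\infty(A)$ with $\|F\|_2=1$. The norm of $\sP^A_r$ on $L^2(\gamma)$ is
$e^{-r\lambda(A)}$. Substituting $F=e^{|z|^2/4}\tilde F$ shows that
$\lambda(A)+n/2$ is the first Dirichlet eigenvalue of $-\Delta+|z|^2/4$ in $A$.
By scaling,
\begin{equation}\label{eq:scale}
 \lambda(A)+\tfrac n2\le a^2\big(\lambda(aA)+\tfrac n2\big),\qquad a\ge1 .
\end{equation}
Thus $\lambda(K_\tau)$ is continuous in $\tau$ for every tube. A cut-off function
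gives $\lambda(B(0,R))\lesssim e^{-R^2/8}$ for $R\ge2$, so the integrals
\begin{equation}\label{eq:IJ}
 I(K)=\int_\R\lambda(K_\tau)\,d\tau,\qquad J(K)=\int_\R\lambda(K^-_\tau)\,d\tau
\end{equation}
are finite. For the tube of $D$ we denote them by $I$ and $J$, in agreement with
\eqref{eq:I}.

Let $\phi_A>0$ be the ground state, normalized in $L^2(\gamma)$ and extended by
zero, and let $\rho_A=\phi_A^2\gamma$. The function $\phi_A$ is log-concave,
because it is a limit of multiples of the log-concave functions $\sP_r^A1$ as
$r\to\infty$ (cf. \cite{BrL,CFLS}). Hence $\rho_A$ satisfies the logarithmic
Sobolev inequality with the Gaussian constant \cite{BL}:
\begin{equation}\label{eq:LSI}
 \Ent_{\rho_A}(F^2)\le2\mathcal E_A(F),\qquad
 \mathcal E_A(F)=\int|\nabla F|^2d\rho_A
 =\int\big(|\nabla(\phi_AF)|^2-\lambda(A)\phi_A^2F^2\big)d\gamma .
\end{equation}
This holds for $F\in C_c^\infty(A)$, and by closure whenever
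$\phi_AF\in H_0^1(A,\gamma)$. Write $\cH$ for relative entropy. For convex
$A'\subset A$, the choice $F=\phi_{A'}/\phi_A$ gives
\begin{equation}\label{eq:ent}
 \cH(\rho_{A'}|\rho_A)\le2\big(\lambda(A')-\lambda(A)\big).
\end{equation}
We shall combine this with the Gibbs inequality
\begin{equation}\label{eq:gibbs}
 \int\log F\,d\rho'\le\cH(\rho'|\rho)+\log\int F\,d\rho .
\end{equation}
In particular, $2\lambda(A)\ge\cH(\rho_A|\gamma)\ge-\log\gamma(A)\ge\gamma(A^c)$.
Together with a cut-off function on $[c-1,c]$, this yields
\begin{equation}\label{eq:nu}
 \log\nu(c)\sim-c^2/2\qquad(c\to\infty).
\end{equation}
Also $0<\nu(c)\le\nu(0)=1$ for $c\ge0$.

For $0\le u\le1$ define $G_A(u)=\int\log(u/\phi_A)\,d\rho_A\in[-\infty,0]$. By
\eqref{eq:ent} and \eqref{eq:gibbs} with the reference measure $\gamma$,
\begin{equation}\label{eq:ends}
 G_A(1)\ge-\lambda(A),\qquad G_A(u)\le\log\|u\|_1+\lambda(A).
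\end{equation}
The next proposition shows how this functional changes in one unit of time.

\begin{prop}\label{prop:step}
Let $A',A''\subset A$ be nonempty open convex sets, and let $0\le u\le1$. Then
\[
 G_{A''}(\sP^A_1u)\ge G_{A'}(u)-3\lambda(A')-3\lambda(A'')+5\lambda(A).
\]
\end{prop}

\begin{proof}
Write $\phi,\rho,\lambda$ for $\phi_A,\rho_A,\lambda(A)$. The operators
$Q_rF=e^{r\lambda}\phi^{-1}\sP_r^A(\phi F)$ form a conservative symmetric
diffusion semigroup on $L^2(\rho)$, with Dirichlet form $\mathcal E_A$. We recall
the standard derivation of reverse hypercontractivity. Let $F$ be bounded and
bounded away from zero, and put $F_r=Q_rF$ and $q=q(r)=1-e^{2r}/2$. For $q\ne0$,
by \eqref{eq:LSI},
\[
 \frac d{dr}\log\Big(\int F_r^qd\rho\Big)^{1/q}
 =\frac{2(1-q)}{q^2\int F_r^qd\rho}
 \Big(2\mathcal E_A(F_r^{q/2})-\Ent_\rho(F_r^q)\Big)\ge0 .
\]
The function being differentiated is continuous through $q=0$. Since
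$q(0)=\frac12$ and $q(1)<-1$, we get
\[
 \Big(\int(Q_1F)^{-1}d\rho\Big)^{-1}\ge\Big(\int F^{1/2}d\rho\Big)^2 .
\]
By monotone convergence this extends to $F=u/\phi$.

We may assume $G_{A'}(u)>-\infty$. Put $\cH'=\cH(\rho_{A'}|\rho)$ and
$\cH''=\cH(\rho_{A''}|\rho)$. Applying \eqref{eq:gibbs} to $1/Q_1F$ and to
$F^{1/2}$, we obtain
\[
 \int\log Q_1F\,d\rho_{A''}\ge2\log\int F^{1/2}d\rho-\cH''
 \ge\int\log F\,d\rho_{A'}-2\cH'-\cH''.
\]
The left-hand side equals $\lambda+G_{A''}(\sP_1^Au)+\frac12\cH''$, and
$\int\log F\,d\rho_{A'}=G_{A'}(u)+\frac12\cH'$. Hence
$G_{A''}(\sP_1^Au)\ge G_{A'}(u)-\lambda-\frac32(\cH'+\cH'')$, and \eqref{eq:ent}
finishes the proof.
\end{proof}

We also need a bound on the change of $\lambda$ that is linear in the removed
volume.

\begin{prop}\label{prop:lip}
If $A'\subset A$ are open convex sets and $\lambda(A')\le\Lambda$, then
\[
 \lambda(A')-\lambda(A)\le C(n,\Lambda)\,\mu(A\setminus A').
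\]
\end{prop}

\begin{proof}
By intersecting with large balls and passing to the limit, we may assume that $A$
is bounded. Write $\phi=\phi_A$ and $\phi'=\phi_{A'}$. We have
$\phi\le e^\Lambda\sP_1\phi$, so Mehler's formula and the Cauchy--Schwarz
inequality give
\[
 \phi(z)\lesssim e^{|z|^2/(2+2e^2)}\le e^{|z|^2/16}.
\]
After rescaling the ball $B(z,(1+|z|)^{-1})$ to unit size, the equation
$L\phi=-\lambda(A)\phi$ has uniformly bounded coefficients. The usual barrier at a
supporting hyperplane and the interior gradient estimate \cite[Chapter 3]{GT}
therefore give $|\nabla\phi(z)|\lesssim(1+|z|)e^{|z|^2/16}$ in $A$. The same
applies to $\phi'$ in $A'$. Thus
\[
 \phi(z)\lesssim(1\wedge\delta_A(z))e^{|z|^2/8},\qquad
 |\nabla\phi'(z)|\lesssim e^{|z|^2/8}.
\]
Dirichlet eigenfunctions of bounded convex domains belong to $H^2$
\cite[Theorem 3.2.1.2]{G}. Green's formula in $A'$ now yields
\[
 \big(\lambda(A')-\lambda(A)\big)\int\phi\phi'\,d\gamma
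 \le\int_{\partial A'}\phi\,|\nabla\phi'|\,e^{-|z|^2/2}dS
 \lesssim\int_{\partial A'}(1\wedge\delta_A)\,e^{-|z|^2/4}dS .
\]
By Jensen's inequality and \eqref{eq:ent},
$\int\phi\phi'd\gamma\ge\exp(-\frac12\cH(\rho_{A'}|\rho_A))\ge e^{-\Lambda}$.

Finally, the nearest point projection maps $\{w:\dist(w,A')=r\}$ onto
$\partial A'$ and is $1$-Lipschitz. If the image $z$ of $w$ satisfies
$\delta_A(z)>r$, then $w\in A\setminus A'$. By the coarea formula,
\[
 \mu(A\setminus A')\ge\int_0^1\!\!\int_{\partial A'}
 \mathbf 1_{\{\delta_A(z)>r\}}e^{-(|z|+1)^2/8}dS\,dr
 \gtrsim\int_{\partial A'}(1\wedge\delta_A)\,e^{-|z|^2/4}dS .\qedhere
\]
\end{proof}

\section{Upper bounds}

The upper bound comes from freezing the tube on short time intervals.

\begin{thm}\label{thm:upper}
For every tube, $\Pi_K\le e^{-I(K)}$.
\end{thm}

\begin{proof}
Divide $[-N,N]$ into intervals $[\tau_j,\tau_j+r]$, and put $A_j=e^rK_{\tau_j}$.
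On the $j$-th interval, $K_\tau\subset A_j\subset e^{2r}K_\tau$ by
\eqref{eq:tube}. By the Markov property, $\Pi_K$ is at most the norm of the
product of the operators $\sP_r^{A_j}$. Hence
\[
 \Pi_K\le\exp\Big(-r\sum_j\lambda(A_j)\Big)
 \le\exp\Big(-\int_{-N}^N\lambda(e^{2r}K_\tau)\,d\tau\Big).
\]
Let $r\to0$, using \eqref{eq:scale}, and then let $N\to\infty$.
\end{proof}

The set \eqref{eq:KD} lies in a half-space whose boundary is at distance
$g(\tau)$ from the origin. The eigenvalue of this half-space is $\nu(g(\tau))$, so
we obtain the following.

\begin{cor}\label{cor:upper}
For every convex domain and all $t,x,y$, we have $h_D\le e^{-I}\le e^{-I_0}$.
\end{cor}

\section{Lower bounds}

We begin with a bound that needs no fatness.

\begin{thm}\label{thm:lower}
For every tube, $\Pi_K\ge\exp\big(-I(K)-6(J(K)-I(K))\big)$.
\end{thm}

\begin{proof}
For $k\in\Z$ let $A_k=\bigcap_{\tau\in[k,k+1]}K_\tau$. Both $K_k^-$ and
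$K_{k+1}^-$ are contained in $A_k$. Put $u_{-N}=1$ and $u_{k+1}=\sP_1^{A_k}u_k$,
so that $\Pi_K[-N,N]\ge\|u_N\|_1$. Apply Proposition \ref{prop:step} with
$(A',A,A'')=(K^-_k,A_k,K^-_{k+1})$, sum over $k$, and use \eqref{eq:ends} at both
ends. This gives
\[
 \log\Pi_K[-N,N]\ge-\lambda(K^-_{-N})-\lambda(K_N^-)
 -\sum_{k=-N}^{N-1}\big(3\lambda(K_k^-)+3\lambda(K_{k+1}^-)-5\lambda(A_k)\big).
\]
We have $\lambda(A_k)\ge\int_k^{k+1}\lambda(K_\tau)d\tau$. Letting $N\to\infty$,
we get
\[
 \log\Pi_K\ge5I(K)-6\sum_{k\in\Z}\lambda(K_k^-).
\]
The same holds with $\Z$ replaced by $\theta+\Z$. It remains to integrate over
$\theta\in[0,1]$.
\end{proof}

This completes the proof of \eqref{eq:spectral}. For half-lines, $\lambda(K^-_\tau)$
is the maximum of $\nu\circ g$ on $[\tau-1,\tau+1]$. So $J(K)-I(K)$ is at most
twice the total variation of $\nu\circ g$, which gives the next statement.

\begin{cor}\label{cor:1d}
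Let $f>0$ be continuous and concave on $[0,1]$, and let $V$ be the total variation
of $\nu\circ g$. Then $e^{-I_0[f]-12V}\le\Psi[f]\le e^{-I_0[f]}$.
\end{cor}

When $J-I$ is large, we need to cut tubes and glue them together with only a
constant loss. For an integer $k\in[i,j]$ put
\[
 u_k(z)=\PP(U\in K\text{ on }[i,k]\mid U_k=z),\qquad
 v_k(z)=\PP(U\in K\text{ on }[k,j]\mid U_k=z).
\]

\begin{lem}\label{lem:glue}
Let $K$ be a $\kappa$-fat tube, let $i,j\in\Z\cup\{\pm\infty\}$, and let $k$ be an
integer with $i\le k<j$. With constants depending only on $n$ and $\kappa$:
\begin{itemize}
\item[(a)] $\|u_k\|_4\approx\Pi_K[i,k]\approx\Pi_K[i,k+1]$;
\item[(b)] $\Pi_K[i,j]\approx\Pi_K[i,k]\,\Pi_K[k,j]$;
\item[(c)] $\PP(E,\ U\in K\text{ on }[i,j])\lesssim\Pi_K[i,j]\,\PP(E)^{1/2}$ for
every event $E$ determined by the path of $U$ on $[k,k+1]$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $i,j$ are finite and then pass to the limit. Let
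\[
 C_k^\eta=\{z:\ |z|\le1/\eta,\ \delta_{K_k}(z)\ge\eta\}.
\]
By fatness, $\gamma(C_k^{\kappa/2})\ge c$. Moreover,
$\gamma(K_k\setminus C_k^\eta)\to0$ as $\eta\to0$, uniformly over convex sets
$K_k$. Indeed, the level sets of $\delta_{K_k}$ bound convex sets, so by the coarea
formula the volume of $\{0<\delta_{K_k}<\eta\}\cap B(0,R)$ is at most
$\eta|\partial B(0,R)|$.

Let $q_k(z,z')$ be the transition density, with respect to $\gamma$, from time $k$
to time $k+1$ of $U$ killed on leaving the tube. If $z\in C_k^\eta$ and
$z'\in C^\eta_{k+1}$, then by \eqref{eq:tube} and convexity
\[
 B\big((1-r)e^{-r}z+re^{r-1}z',\ \eta/e\big)\subset K_{k+r},\qquad0\le r\le1 .
\]
The centres form a path from $z$ to $z'$ with speed at most $C/\eta$. By the
Cameron--Martin formula, the bridge of $U$ stays in these balls with probability
at least $c(n,\eta)$. Consequently
\begin{equation}\label{eq:core}
 q_k\ge c(n,\eta)>0\quad\text{on }C_k^\eta\times C_{k+1}^\eta .
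\end{equation}

Put $m_k=\int_{C_k^{\kappa/2}}u_k\,d\gamma$, $a_k=\|u_k\|_2$ and $a_{i-1}=1$. By
\eqref{eq:core}, $m_{k+1}\ge\theta m_k$ for some
$\theta=\theta(n,\kappa)\in(0,1)$. By Nelson's inequality, $\|u_k\|_4\le a_{k-1}$.
We claim that, for some $c_0=c_0(n,\kappa)>0$,
\begin{equation}\label{eq:claim}
 m_k\ge c_0a_{k-1}\qquad\text{for all }k\ge i .
\end{equation}
For $k=i$ this holds because $m_i=\gamma(C_i^{\kappa/2})$. Assume it for $k$. If
$a_k<\theta a_{k-1}$, then $m_{k+1}\ge\theta c_0a_{k-1}\ge c_0a_k$. Otherwise
$\|u_k\|_4\le a_k/\theta$, and H\"older's inequality gives
$\|u_k\|_1\ge a_k^3/\|u_k\|_4^2\ge\theta^2a_k$. Choose
$\eta=\eta(n,\kappa)\le\kappa/2$ with $\gamma(K_k\setminus C_k^\eta)\le\theta^4/4$.
By the Cauchy--Schwarz inequality, $\int_{C_k^\eta}u_kd\gamma\ge\theta^2a_k/2$.
Now \eqref{eq:core} gives $m_{k+1}\ge c_1a_k$, with $c_1=c_1(n,\kappa)$ independent
of $c_0$. This proves \eqref{eq:claim} if $c_0$ is small enough.

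Since $\Pi_K[i,k]=\|u_k\|_1$, we conclude that
\[
 c_0\|u_k\|_4\le m_k\le\Pi_K[i,k]\le\|u_k\|_4,\qquad
 \Pi_K[i,k+1]\ge m_{k+1}\ge c_0\Pi_K[i,k],
\]
which proves (a). By reversibility, the same bounds hold for the functions $v_k$.
So \eqref{eq:core} gives
\begin{equation}\label{eq:44}
 \Pi_K[i,j]=\iint u_k(z)q_k(z,z')v_{k+1}(z')\,\gamma(dz)\gamma(dz')
 \gtrsim\|u_k\|_4\|v_{k+1}\|_4 .
\end{equation}
This implies the lower bound in (b). The upper bound follows from
$\Pi_K[i,j]=\int u_kv_kd\gamma\le\|u_k\|_2\|v_k\|_2$. Finally, the probability in
(c) is at most
\[
 \mathbb E\big[u_k(U_k)\,\mathbf 1_E\,v_{k+1}(U_{k+1})\big]
 \le\|u_k\|_4\,\PP(E)^{1/2}\,\|v_{k+1}\|_4,
\]
and we apply \eqref{eq:44}.
\end{proof}

Part (c) allows us to perturb a tube over infinitely many scales.

\begin{lem}\label{lem:stab}
Let $K,K'$ be $\kappa$-fat tubes, and let $B,\beta>0$. Assume that
\[
 \delta_{K_\tau}(z)+\delta_{K'_\tau}(z)\le Be^{\beta\tau}(1+|z|)^2
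 \qquad\text{for all }\tau\le0\text{ and }z\in K_\tau\triangle K'_\tau .
\]
Then $\Pi_K[-\infty,0]\approx\Pi_{K'}[-\infty,0]$, with constants depending on
$n,\kappa,B,\beta$.
\end{lem}

\begin{proof}
Fix an integer $k<0$. For $r\ge0$ let $\Phi(r)$ be the probability that
$\delta_{K_\tau}(U_\tau)>r$ for all $\tau\in[k,k+1]$. The function
$\delta_{K_\tau}$ is concave on $K_\tau$ and the law of $U$ is log-concave, so
$\Phi$ is log-concave. All these sets $K_\tau$ contain $e^{-1}K_k$, and hence a
common ball of radius $\kappa/e$ inside $B(0,1)$. So $\Phi(r_0)\ge c$ for
$r_0=\kappa/(2e)$. It follows that $\Phi(r)\ge c^{r/r_0}\Phi(0)$ for $r\le r_0$,
and thus $\Phi(0)-\Phi(r)\lesssim r$ for all $r\geq0$.

Let $E_k$ be the event that, during $[k,k+1]$, the process stays in $K$ but not in
$K'$. On $E_k$, either $|U_\tau|>|k|$ or
$0<\delta_{K_\tau}(U_\tau)\le Be^{\beta(k+1)}(1+|k|)^2$ at some time
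$\tau\in[k,k+1]$. Therefore
\[
 \PP(E_k)\lesssim e^{-ck^2}+e^{\beta k}(1+|k|)^2 .
\]
By Lemma \ref{lem:glue}(c), for a suitable integer $N=N(n,\kappa,B,\beta)$,
\[
 \Pi_{K'}[-\infty,-N]\ge\Pi_K[-\infty,-N]\Big(1-C\sum_{k<-N}\PP(E_k)^{1/2}\Big)
 \ge\tfrac12\Pi_K[-\infty,0].
\]
Applying Lemma \ref{lem:glue}(a) $N$ times, we get
$\Pi_{K'}[-\infty,0]\gtrsim\Pi_K[-\infty,0]$. The reverse bound follows by
symmetry.
\end{proof}

\section{Two-sided estimates}

\subsection{General results}

Let $S_D(t,x,y)=\PP^x\big(W_r+r(y-x)/t\in D\text{ for }0\le r\le t/2\big)$.

\begin{thm}\label{thm:fact}
For every convex domain $D$ and every $\kappa$-fat triple $(t,x,y)$,
\[
 p_D(t,x,y)\approx S_D(t,x,y)\,p(t,x,y)\,S_D(t,y,x),
\]
with constants depending only on $n$ and $\kappa$.
\end{thm}

\begin{proof}
Let $K$ be the tube of $D$. By Lemma \ref{lem:glue}(b),
$h_D\approx\Pi_K[-\infty,0]\,\Pi_K[0,\infty]$. On $[0,t/2]$, the law of the drifted
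motion has density $2^{-n/2}e^{|U_0|^2/4}$ with respect to the law of the bridge.
So, with $i=-\infty$ in the definition of $u_0$,
\[
 S_D(t,x,y)=2^{-n/2}\int e^{|z|^2/4}u_0(z)\,\gamma(dz).
\]
Since $e^{|z|^2/4}\in L^{4/3}(\gamma)$, we have
$\|u_0\|_1\lesssim S_D(t,x,y)\lesssim\|u_0\|_4$. Lemma \ref{lem:glue}(a) gives
$S_D(t,x,y)\approx\Pi_K[-\infty,0]$. In the same way,
$S_D(t,y,x)\approx\Pi_K[0,\infty]$.
\end{proof}

For smooth domains, each half of the tube can be replaced by a tube of parallel
half-spaces. This yields \eqref{eq:main}.

\begin{thm}\label{thm:smooth}
Let $D\in\mathcal C^{1,\alpha}_M$, $x,y\in D$ and $0<t<T$. Put
$f(s)=\delta_D((1-s)x+sy)/\sqrt{2t}$. Then
\[
 p_D(t,x,y)\approx p(t,x,y)\,\Psi[f]\qquad\text{and}\qquad I_0\le I\le I_0+C,
\]
with constants depending only on $n,\alpha,M,T$.
\end{thm}

\begin{proof}
Put $\beta=\alpha/(1+\alpha)$. We first show that
\begin{equation}\label{eq:normals}
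 |e_{\ell_s}-e_x|\lesssim\delta_D(\ell_s)^\beta,\qquad0\le s\le\tfrac12 .
\end{equation}
Let $a=\ell_s$ and suppose that $\vartheta=|e_a-e_x|>0$. The affine function
$d(v)=\delta_D(a)-(v-a)\cdot e_a$ is positive on $D$. Hence
$d(x)\le2d(a)=2\delta_D(a)$. Take $w=r(e_a-e_x)/\vartheta$, where
$4Mr^\alpha=\vartheta/2$. Then $w\cdot e_a=-w\cdot e_x=r\vartheta/2$, and
$x+w\in D$ by \eqref{eq:sandwich}. So $d(x+w)>0$, which gives
$r\vartheta/2<2\delta_D(a)$. This is \eqref{eq:normals}.

Let $K$ be the tube of $D$. Write $e=e_{\ell_s}$, $g=g(\tau)$ and
$\sigma=\sigma_\tau\le\sqrt{2T}e^{-|\tau|}$. By \eqref{eq:sandwich},
\begin{equation}\label{eq:Ksand}
 \{z:z\cdot e+4M\sigma^\alpha|z|^{1+\alpha}<g\}\subset K_\tau\subset\{z:z\cdot e<g\}.
\end{equation}
We compare $K$ with the tube $K'_\tau=\{z:z\cdot e_x<g(\tau)\}$. Let $\tau\le0$ and
$z\in K_\tau\triangle K'_\tau$. Both sets contain $B(0,g)$, so
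$\delta_D(\ell_s)=\sigma g\le\sigma|z|$. By \eqref{eq:normals},
$|z\cdot(e-e_x)|\lesssim\sigma^\beta|z|^{1+\beta}$. Moreover, \eqref{eq:Ksand} gives
\begin{align*}
 \delta_{K_\tau}(z)&\le g-z\cdot e\le z\cdot(e_x-e)
 &&\text{if }z\in K_\tau\setminus K'_\tau,\\
 \delta_{K'_\tau}(z)&=g-z\cdot e_x\le z\cdot(e-e_x)+4M\sigma^\alpha|z|^{1+\alpha}
 &&\text{if }z\in K'_\tau\setminus K_\tau .
\end{align*}
Both right-hand sides are $\lesssim e^{\beta\tau}(1+|z|)^2$, so Lemma
\ref{lem:stab} applies. Writing $U^1$ for the first coordinate of $U$, we obtain
\[
 \Pi_K[-\infty,0]\approx\PP\big(U^1_\tau<g(\tau)\text{ for all }\tau\le0\big).
\]
Exchanging $x$ and $y$ gives the corresponding statement for $\tau\ge0$. We now
apply Lemma \ref{lem:glue}(b) to $K$ and to the tube of half-lines
$(-\infty,g(\tau))$, and get $h_D\approx\Psi[f]$.

The two outer sets in \eqref{eq:Ksand} differ by a set of $\mu$-measure
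$O(\sigma^\alpha)$. Indeed, its part in $B(0,k)$ lies in a slab of width
$4M\sigma^\alpha k^{1+\alpha}$, and we sum over the shells $k-1\le|z|<k$. By
fatness, $\lambda(K_\tau)$ is bounded. So Proposition \ref{prop:lip} gives
$0\le\lambda(K_\tau)-\nu(g(\tau))\lesssim e^{-\alpha|\tau|}$, and we integrate in
$\tau$.
\end{proof}

By Corollary \ref{cor:1d}, it follows that $h_D\approx e^{-I_0}$ whenever the
total variation of $\nu\circ g$ stays bounded. The next theorem gives a geometric
criterion, which needs no smoothness.

\begin{thm}\label{thm:tame}
Let $D$ be a tame convex domain. For every $\kappa$-fat triple $(t,x,y)$,
\[
 e^{-C(n,\kappa)N(D)}\,p(t,x,y)\,e^{-I}\le p_D(t,x,y)\le p(t,x,y)\,e^{-I}.
\]
If in addition $D\in\mathcal C^{1,\alpha}_M$, then $p_D\approx p\,e^{-I_0}$ for all
$x,y\in D$ and $t<T$, with constants depending on $n,\alpha,M,T$ and $N(D)$.
\end{thm}

\begin{proof}
For fixed $z$, the closed set $Z_z=\{\tau:z\notin K_\tau\}$ is a union of at most
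$N(D)$ intervals. We have $z\in K_\tau\setminus K^-_\tau$ exactly when
$0<\dist(\tau,Z_z)\le1$. The set of such $\tau$ has measure at most $2N(D)$. Since
$K^-_\tau\supset e^{-1}K_\tau$, fatness gives
$\lambda(K_\tau^-)\le\Lambda(n,\kappa)$. By Proposition \ref{prop:lip} and Fubini's
theorem,
\[
 J-I\lesssim\int_\R\mu(K_\tau\setminus K^-_\tau)\,d\tau\le2N(D)\,\mu(\R^n).
\]
The first assertion now follows from \eqref{eq:spectral}, and the second from
Theorem \ref{thm:smooth}.
\end{proof}

\subsection{Examples}

We first compute $I$ for a polyhedron $D=\{d_1>0,\dots,d_m>0\}$, where the $d_i$
are affine functions with unit gradients $w_i$. Let $\mathcal F$ be the family of
sets $F\subset\{1,\dots,m\}$ such that the functions $d_i$, $i\in F$, have a common
zero in $\overline D$. For $F\in\mathcal F$, the cone
$\Gamma_F=\{z:z\cdot w_i>0,\ i\in F\}$ contains a translate of $D$ and so is
nonempty. Let $\chi(F)$ be the degree of homogeneity of the positive harmonic
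function in $\Gamma_F$ vanishing on its boundary, with $\chi(\emptyset)=0$. This
function is the ground state of $L$ in $\Gamma_F$, so $\lambda(\Gamma_F)=\chi(F)$.
Define $d_F=\sum_{i\in F}d_i$, and define numbers $\omega(F)$ recursively by
\[
 \sum_{F'\subset F}\omega(F')=\chi(F),\qquad F\in\mathcal F .
\]

\begin{thm}\label{thm:poly}
For $x,y\in D$ and $t<T$, with constants depending on $d_1,\dots,d_m$ and $T$,
\[
 p_D(t,x,y)\approx p(t,x,y)\prod_{\emptyset\ne F\in\mathcal F}
 \Big(1\wedge\frac{d_F(x)d_F(y)}t\Big)^{\omega(F)} .
\]
If all the $d_i$ vanish at the origin, one may take $T=\infty$.
\end{thm}

\begin{proof}
If $F\notin\mathcal F$, then $\inf_Dd_F>0$, since an affine function that is
bounded below on a closed polyhedron attains its infimum. So there is
$\varepsilon\in(0,1]$ such that $\{i:d_i(a)<\varepsilon\sqrt t\}\in\mathcal F$ for
all $a\in D$ and $t<T$. For a cone, $\varepsilon=1$ works for all $t$. If $F$ is
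this set of indices, then $D\supset a+(\Gamma_F\cap B(0,\varepsilon\sqrt t))$.
Hence all the triples considered are uniformly fat. As $D$ is tame, Theorem
\ref{thm:tame} gives $h_D\approx e^{-I}$.

We have $K_\tau=\{z:z\cdot w_i>-g_i(\tau),\ 1\le i\le m\}$, where
\[
 g_i(\tau)=\frac{d_i(\ell_s)}{\sigma_\tau}
 =\frac{e^{-\tau}d_i(x)+e^\tau d_i(y)}{\sqrt{2t}} .
\]
Let $F_\tau=\{i:g_i(\tau)<\varepsilon\}\in\mathcal F$. The set
$K_\tau\cap\Gamma_{F_\tau}$ contains $\Gamma_{F_\tau}\cap B(0,\varepsilon)$, so its
eigenvalue is bounded. The set $K_\tau\triangle\Gamma_{F_\tau}$ is covered by the
slabs $\{-g_i<z\cdot w_i\le0\}$, $i\in F_\tau$, and the half-spaces
$\{z\cdot w_i\le-g_i\}$, $i\notin F_\tau$. Applying Proposition \ref{prop:lip}
twice, we get
\[
 |\lambda(K_\tau)-\chi(F_\tau)|\lesssim\sum_i\big(g_i(\tau)\wedge g_i(\tau)^{-1}\big).
\]
Each $g_i$ has the form $c\cosh(\tau-\tau_0)$, so the integral of the right-hand
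side is bounded uniformly in $c$ and $\tau_0$. Thus
\[
 I=\int_\R\chi(F_\tau)\,d\tau+O(1)
 =\sum_{\emptyset\ne F\in\mathcal F}\omega(F)\,|\{\tau:F\subset F_\tau\}|+O(1).
\]
With $g_F=\sum_{i\in F}g_i$, the set $\{\tau:F\subset F_\tau\}$ lies between
$\{g_F<\varepsilon\}$ and $\{g_F<m\varepsilon\}$. Both of these have measure
$\log^+\!\big(t/(d_F(x)d_F(y))\big)+O(1)$.
\end{proof}

\begin{cor}
The following estimates hold for all $x,y\in D$ and $t>0$.
\begin{itemize}
\item[(a)] If $D=\{d_1>0,d_2>0\}\subset\R^2$ is a wedge with vertex $0$ and angle
$\vartheta\in(0,\pi)$, then
\[
 h_D\approx\Big(1\wedge\frac{d_1(x)d_1(y)}t\Big)\Big(1\wedge\frac{d_2(x)d_2(y)}t\Big)
 \Big(1\wedge\frac{|x||y|}t\Big)^{\pi/\vartheta-2}.
\]
\item[(b)] If $D$ is the Weyl chamber of a finite reflection group with reduced
positive root system $R_+$, then
\[
 h_D\approx\prod_{\xi\in R_+}\Big(1\wedge\frac{(\xi\cdot x)(\xi\cdot y)}t\Big).
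\]
\end{itemize}
The constants depend on $\vartheta$ and on $R_+$, respectively.
\end{cor}

\begin{proof}
In (a) we have $\chi(\{1\})=\chi(\{2\})=1$, $\chi(\{1,2\})=\pi/\vartheta$, and
$d_1(x)+d_2(x)\approx|x|$ on $D$.

In (b) the $w_i$ are the normalized simple roots. The positive harmonic function of
$\Gamma_F$ is $\prod(\xi\cdot z)$, taken over the positive roots in the span of
$\{w_i:i\in F\}$. So $\omega(F)$ is the number of positive roots whose expansion
involves exactly the $w_i$ with $i\in F$. For each such root,
$\xi\cdot x\approx d_F(x)$ on $D$.
\end{proof}

By the reflection formula for $p_D$ and the alternating sum formula for spherical
functions, (b) gives \cite[Conjecture 2.1]{GS}.

\begin{exmp}
The stadium, that is, the open $1$-neighbourhood of $[-1,1]\times\{0\}$ in $\R^2$,
is semialgebraic and $\mathcal C^{1,1}$. So $h_D\approx e^{-I_0}$ for all $x,y$ and
$t<T$. To illustrate, take the points of \cite[Example 5.1]{S} at which both bounds
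\eqref{eq:S} fail to be sharp: $x_1<-1$, $y_1>1$, $x_2=y_2=1-t^\theta$ and
$\delta_D(x),\delta_D(y)<t^{1+\theta}$, where $\frac12<\theta<\frac23$ and $t$ is
small. For $s\le\frac12$,
\[
 g\approx\frac{\delta_D(x)+(st^{\theta/2}\wedge t^\theta)}{\sqrt{ts}} .
\]
By Proposition \ref{prop:lip},
$|\nu(c)-\mathbf 1_{\{c<1\}}|\lesssim c\wedge c^{-1}$. So, up to a bounded error,
this half of $I_0$ is the integral of $ds/(2s)$ over
$[\delta_D(x)^2/t,\,t^{1-\theta}]\cup[t^{2\theta-1},\frac12]$. Adding the other
half, we recover $h_D\approx\delta_D(x)\delta_D(y)t^{3\theta-3}$, as found in
\cite{S}.
\end{exmp}

It remains to explain why \eqref{eq:main} has no elementary replacement. The reason
is that a single smooth domain can exhibit every profile.

\begin{lem}\label{lem:univ}
There is a bounded, strictly convex $\mathcal C^\infty$ domain $D_*\subset\R^2$
with the following property. For every continuous concave $f:[0,1]\to(0,\infty)$
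and every $\eta\in(0,1)$, there are $x,y\in D_*$ and $\varepsilon\in(0,1)$ such
that
\[
 (1-\eta)f(s)\le\delta_{D_*}(\ell_s)/\varepsilon\le(1+\eta)f(s),\qquad0\le s\le1 .
\]
\end{lem}

\begin{proof}
Let $(f_j)_{j\ge1}$ list, each infinitely often, the polynomials with rational
coefficients that satisfy $f_j>0$ and $f_j''<0$ on $[0,1]$. By Bernstein
approximation, they are uniformly dense among the functions $f$ above. Choose
smooth functions $\zeta_j\ge0$, positive exactly on
$(\frac12\cdot4^{-j},4\cdot4^{-j})$, with
\[
 \zeta_j\big(4^{-j}(1+s)\big)=-16^jf_j''(s),\qquad0\le s\le1 .
\]
The other functions $\zeta_i$ vanish on $[4^{-j},2\cdot4^{-j}]$. Choose
$\varepsilon_j>0$ with $\varepsilon_j(1+\|\zeta_j\|_{C^j}+\max f_j)\le2^{-j}$.
Define $\varphi$ by $\varphi(0)=\varphi'(0)=0$ and
$\varphi''(u)=\sum_j\varepsilon_j\zeta_j(|u|)$. Then $\varphi$ is smooth, and
$\varphi''(u)>0$ for $0<|u|<1$. Complete its graph over $[-\frac12,\frac12]$ to the
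boundary of a bounded, smooth, strictly convex domain $D_*$.

The point
\[
 \Big(4^{-j}(1+s),\ \varphi\big(4^{-j}(1+s)\big)+\varepsilon_jf_j(s)\Big)
\]
has zero second derivative in $s$. For large $j$ it therefore equals $\ell_s$ for
some $x,y\in D_*$. Its vertical distance to the graph is $\varepsilon_jf_j(s)$. As
$j\to\infty$, these segments shrink to the origin, where $\varphi'=0$. Hence
$\delta_{D_*}(\ell_s)/(\varepsilon_jf_j(s))\to1$ uniformly in $s$. It suffices to
take $j$ large with $f_j$ close to $f$.
\end{proof}

We call a function \emph{elementary} if it is definable in the real field with
exponentiation and restricted analytic functions. This covers every finite
expression built from arithmetic operations, real powers, $\exp$, $\log$, $\min$,
$\max$, and case distinctions given by inequalities. The structure is o-minimal
\cite{DM}. Therefore definable maps do not increase dimension, and
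$\dim(\overline Z\setminus Z)<\dim Z$ for every nonempty definable set $Z$
\cite[Chapter 4]{vdD}.

\begin{thm}\label{thm:no}
Let $D=D_*$, and consider all $x,y\in D$ and $0<t<1$.
\begin{itemize}
\item[(a)] Let $m\geq1$, let $q:D\times D\to\R^m$ be any map, and let
$\Theta:(0,\infty)\times\R^m\to(0,\infty)$ be elementary. Then $h_D(t,x,y)$ is not
comparable to $\Theta(t,q(x,y))$.
\item[(b)] We have $\inf h_D\,e^{I}=0$. Thus tameness cannot be omitted from
\eqref{eq:tame}.
\end{itemize}
\end{thm}

\begin{proof}
Fix a continuous concave $f>0$ and an integer $N\geq1$. The function
$a\mapsto\Psi[af]$ is positive and log-concave on $(0,\infty)$, hence continuous.
The function $a\mapsto I_0[af]$ is continuous by dominated convergence. Apply Lemma
\ref{lem:univ} with $\eta$ small enough, and put $t_1=\varepsilon^2/2$. The profile
of $(t_1/i^2,x,y)$ lies between $(1-\eta)if$ and $(1+\eta)if$. So Theorem
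\ref{thm:smooth} gives
\begin{equation}\label{eq:transfer}
 h_D(t_1/i^2,x,y)\approx\Psi[if]\quad(1\le i\le N),\qquad
 I(t_1,x,y)\le I_0[f]+C,
\end{equation}
with constants independent of $f$. Note also that
\[
 \sqrt{s(1-s)}\cosh(\tau-\tau_0)=\tfrac12\big(e^{\tau_0}(1-s)+e^{-\tau_0}s\big).
\]
Hence any minimum $g$ of functions $c\cosh(\tau-\tau_0)$, over a compact set of
parameters $(c,\tau_0)\in(0,\infty)\times\R$, corresponds to a continuous concave
$f>0$.

(a) Suppose that $h_D\approx\Theta(t,q(x,y))$, and put $N=m+2$. By \eqref{eq:nu},
the functions $c\mapsto\nu(ic)$, $1\le i\le N$, are linearly independent on
$(0,\infty)$. So there are $c_1,\dots,c_N>0$ for which the matrix
$\mathsf A=(\nu(ic_j))_{i,j\le N}$ is invertible. Given $l\in(0,\infty)^N$, take
consecutive closed intervals $\Delta_1,\dots,\Delta_N$ of lengths $l_1,\dots,l_N$,
and let $f$ correspond to
\[
 g(\tau)=\min_jc_j\cosh\big(\dist(\tau,\Delta_j)\big).
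\]
Choose $R$ with $(\min c_j)\cosh R\ge\max c_j$. Then $g=c_j$ at the points of
$\Delta_j$ at distance at least $R$ from its endpoints. Outside
$\bigcup\Delta_j$, the function $g$ grows exponentially with the distance to this
set. Hence $I_0[if]=(\mathsf Al)_i+O(1)$, uniformly in $l$.

Each sublevel set of $g$ is a union of at most $N$ intervals, and $0<\nu\le1$. So
the total variation of $\nu(ig)$ is at most $2N$. By Corollary \ref{cor:1d} and
\eqref{eq:transfer}, for every $l$ there are $t_1>0$ and $\mathsf q\in\R^m$ such
that
\begin{equation}\label{eq:cone}
 -\log\Theta(t_1/i^2,\mathsf q)=(\mathsf Al)_i+O(1),\qquad1\le i\le N,
\end{equation}
again uniformly in $l$. Consider the definable set
\[
 Z=\Big\{\Big(r,\ \big(-r\log\Theta(t_1/i^2,\mathsf q)\big)_{i\le N}\Big):\
 r>0,\ t_1>0,\ \mathsf q\in\R^m\Big\}\subset\R^{N+1}.
\]
It has dimension at most $m+2=N$. Applying \eqref{eq:cone} to $l/r$ and letting
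$r\to0$, we find that $(0,\mathsf Al)\in\overline Z\setminus Z$ for every
$l\in(0,\infty)^N$. These points form a set of dimension $N$, which is a
contradiction.

(b) Let $E=\{U^1_\tau<\cosh\tau\text{ for all }\tau\}$ and
$I_1=\int\nu(\cosh\tau)\,d\tau$. We claim that $\PP(E)<e^{-I_1}$. By stationarity
we may replace $\cosh\tau$ by $g(\tau)=\cosh(\tau-1)=a_1e^{-\tau}+a_2e^\tau$, where
$a_1\ne a_2$. By the reflection principle, the probabilities of staying below $g$
on $(-\infty,0]$ and on $[0,\infty)$, given $U^1_0=z$, are
\[
 u(z)=\big(1-e^{-2a_1(g(0)-z)}\big)_+,\qquad v(z)=\big(1-e^{-2a_2(g(0)-z)}\big)_+ .
\]
These functions are not proportional, so
$\PP(E)=\int uv\,d\gamma<\|u\|_2\|v\|_2$. Now $\|u\|_2^2$ and $\|v\|_2^2$ are the
probabilities of the tubes $(-\infty,g(-|\tau|))$ and $(-\infty,g(|\tau|))$.
Theorem \ref{thm:upper} gives $\|u\|_2\|v\|_2\le e^{-I_1}$, and the claim follows.

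Let $f_{k,l}$ correspond to $\min_{1\le j\le k}\cosh(\tau-jl)$. Then
$I_0[f_{k,l}]\le kI_1$, and $\Psi[f_{k,l}]$ is the probability of the intersection
of $k$ time shifts of $E$. The process $U$ is mixing of all orders, so
$\Psi[f_{k,l}]\to\PP(E)^k$ as $l\to\infty$. By \eqref{eq:transfer},
\[
 \inf h_D\,e^I\lesssim\big(\PP(E)e^{I_1}\big)^k\qquad\text{for every }k,
\]
and the right-hand side tends to zero.
\end{proof}

The map $q$ in (a) may contain any finite list of distances, angles or curvatures
attached to $x$ and $y$, provided they do not depend on $t$. In particular, neither
bound in \eqref{eq:S} is sharp for $D_*$, although this domain is smooth and
strictly convex.

\end{document}
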